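\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Ca}{Cap}
\newcommand{\Cc}{\Ca_{\mathrm{conf}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title{Multiple crossings of the three-dimensional uniform spanning tree and conformal capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
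\maketitle

\begin{abstract}
We determine how unlikely it is for many loop-erased random walks in $\Z^3$ to avoid each other. In the scaling limit, the probability that the uniform spanning tree has $k$ disjoint crossings of a smooth condenser $D$, or $k$ spanning clusters, is $\exp(-(\kappa+o(1))k^{3/2}\Cc(D)^{-1/2})$. Here $\Cc$ is conformal capacity and $\kappa\in(0,\infty)$ does not depend on $D$. We also show that the $k$-arm exponents of three-dimensional loop-erased random walk are asymptotic to $\kappa k^{3/2}/\sqrt{4\pi}$. For the spanning tree, this proves a sharp form of the law proposed by Aizenman for the number of spanning clusters, and the leading-order large-charge asymptotics predicted by conformal field theory.
\end{abstract}

\section{Introduction}
Section~\ref{sec:background} describes the problem and earlier work. The two theorems are in Sections~\ref{sec:res1} and~\ref{sec:res2}. Section~\ref{sec:sketch} explains the ideas behind them, and Section~\ref{sec:outline} says where the proofs can be found.

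\subsection{Background}\label{sec:background}
By Wilson's algorithm, the branches of the uniform spanning tree (UST) are loop-erased random walks (LERW). On $\Z^3$, LERW has a scaling limit \cite{Koz}, which was recently shown to be invariant under inversions \cite{CLS}. There is no analogue of SLE in three dimensions, and very little is known about the critical exponents of this limit.

The interaction between branches is governed by their capacity. Markering \cite{Mar} proved that the capacity of the first $n$ steps of LERW on $\Z^3$ is of order $n^{1/\beta}$, where $\beta$ is the growth exponent, and identified its limit law. So the capacity is comparable to the diameter, whereas a straight segment loses a logarithm. Quantitative hitting estimates go back to \cite{Koz,SS}. As a result, two branches at distance $s$ interact along every stretch of length $s$. In this paper we compute the collective effect of this interaction on a large number of branches.

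The question has arisen in two forms. The first concerns \emph{spanning clusters}, the components of the tree inside a box that join two opposite faces. Benjamini \cite{Ben} asked whether their number is tight in three dimensions, and Angel, Croydon, Hern\'andez-Torres and Shiraishi \cite{ACHS2} proved that it is, with a polynomial tail bound. For critical percolation, Aizenman \cite{Aiz} showed that $k$ spanning clusters have probability $\exp(-\Theta(k^2))$ in the plane, and proposed $\exp(-\Theta(k^{d/(d-1)}))$ in general low dimension.

The second form concerns the \emph{arm exponents}, which govern the probability that $k$ branches started near the origin stay disjoint for a long distance. In the plane they are explicit and quadratic in $k$ \cite{Ken}. In three dimensions the exponent for $k=2$ is $2-\beta$ \cite{Shi}. In physics, LERW is identified with the $O(N)$ model at $N=-2$ \cite{WF}, and the $k$-arm exponent corresponds, up to a term linear in $k$, to the dimension of the lowest operator of charge $k$. The large-charge expansion of Hellerman, Orlando, Reffert and Watanabe \cite{HORW} predicts that such dimensions are asymptotic to a constant times $k^{3/2}$ in three-dimensional $O(N)$ models.

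We prove the $k^{3/2}$ law in both forms, with a sharp constant. To our knowledge, even the order $k^{3/2}$ had not been established for the UST.

\subsection{Crossings of a condenser}\label{sec:res1}
Let $\delta=2^{-n}$ and let $T=T_n$ be the UST of $\delta\Z^3$.

\begin{definition}[Condenser]
A \emph{condenser} is a bounded domain $D\subset\R^3$ with a function $u$, smooth near $\overline D$, such that $\nabla u\neq0$ on $\overline D$ and $\operatorname{div}(|\nabla u|\nabla u)=0$ in $D$. We require $\overline D$ to be the union of the integral curves of $\nabla u$ that run from a surface $E\subset\{u=0\}$ to a surface $F\subset\{u=1\}$. The surface $E$ is compact and connected, with piecewise smooth or empty boundary. If that boundary is empty, $F$ is taken to be the outer boundary of $D$. The \emph{conformal capacity} is
\[
\Cc(D):=\int_D|\nabla u|^3\,dx .
\]
\end{definition}

This is the minimum of $\int_D|\nabla f|^3$ over functions equal to $0$ on $E$ and $1$ on $F$, and it is M\"obius invariant. A box of length $t$ and cross-sectional area $A$ has $\Cc=A/t^2$. The shell $\{r<|x|<R\}$ has $\Cc=4\pi/\log^2(R/r)$.

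Let $N_n(D)$ be the number of components of $T_n\cap D$ that come within $\delta$ of both $E$ and $F$. Let $N_n^*(D)\geq N_n(D)$ be the largest number of vertex-disjoint paths in $T_n\cap D$ that do so.

\begin{theorem}\label{th:main}
There is a constant $\kappa\in(0,\infty)$ such that for every condenser $D$,
\[
\lim_{k\to\infty}\liminf_{n\to\infty}\frac{\log\P(N_n(D)\geq k)}{k^{3/2}}
=\lim_{k\to\infty}\limsup_{n\to\infty}\frac{\log\P(N_n^*(D)\geq k)}{k^{3/2}}
=-\frac{\kappa}{\sqrt{\Cc(D)}} .
\]
\end{theorem}

Although the tree is built from the linear potential theory of random walk, the rate is given by the nonlinear $3$-Laplacian.

\subsection{Arm exponents}\label{sec:res2}
Now let $T$ be the UST of $\Z^3$ and write $B(r)$ for the ball of radius $r$ about $0$. Let $p_k(r,R)$ be the probability that $T$ has $k$ disjoint paths from $B(r)$ to the complement of $B(R)$. Let $q_k(r,R)\leq p_k(r,R)$ be the maximum, over $x_1,\dots,x_k\in B(r)$, of the probability that these points lie in distinct components of $T\cap B(R)$. This is the probability that the $k$ LERWs from $x_1,\dots,x_k$ to infinity, coupled by Wilson's algorithm, do not meet before leaving $B(R)$.

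\begin{theorem}\label{th:arms}
Let $\kappa_*=\kappa/\sqrt{4\pi}$ and $\eps>0$. For all large $k$, all $r\geq r_0(k,\eps)$ and all $R\geq R_0(r,k,\eps)$,
\[
R^{-(\kappa_*+\eps)k^{3/2}}\leq q_k(r,R)\leq p_k(r,R)\leq R^{-(\kappa_*-\eps)k^{3/2}} .
\]
\end{theorem}

The constant $\kappa$ is given by the variational formula \eqref{eq:kappa}. We do not know its value, and we obtain no lower-order terms in $k$.

\subsection{Proof sketch}\label{sec:sketch}
Branches with density $j$ per unit area are spaced $j^{-1/2}$ apart, and each cube of that side costs a constant factor in probability. The cost per unit volume should thus be $\kappa j^{3/2}$. Minimizing $\int|J|^{3/2}$ over divergence-free fields $J$ of flux $k$ gives $k^{3/2}\Cc(D)^{-1/2}$.

We define $\kappa$ as the lowest cost achieved in any box. The upper bound on the probability then follows by cutting $D$ into thin boxes, using a decoupling inequality for the UST and H\"older's inequality.

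The main work is to show that this lowest cost can be achieved everywhere, for every large $k$. In a nearly optimal box with $m$ crossings, we show that most crossings can be cut so that their ends are isolated from the other crossings. The resulting \emph{block} can be copied to any position, orientation and size by Kozma's theorem. Mirror copies can be joined end to end at cost $\exp(-o(m^{3/2}))$, because the ends have enough capacity to be hit by a random walk. We then fill $D$ with rows of blocks that follow the field $|\nabla u|\nabla u$. Gluing by reflection is borrowed from the theory of maximal flows in first-passage percolation \cite{Kes,CT}.

\subsection{Outline}\label{sec:outline}
Section~\ref{sec:prelim} contains the estimates on the tree. The upper bound in Theorem~\ref{th:main} is proved in Section~\ref{sec:upper}. The lower bound and Theorem~\ref{th:arms} are proved in Section~\ref{sec:lower}.

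\section{Estimates on the tree}\label{sec:prelim}
The tree $T$ is the limit of the wired USTs of large boxes. It is connected and one-ended, and it can be sampled by Wilson's algorithm rooted at infinity, with the starting points in any order \cite{LP}. The \emph{ray} $\gamma_x$ is the path in $T$ from $x$ to infinity, and $\cT(X)=\bigcup_{x\in X}\gamma_x$. The path from $a$ to $b$ is $T[a,b]$. The \emph{top} of a finite connected subgraph of $T$ is its unique vertex whose ray leaves it at once. Points of $\R^3$ are identified with nearest vertices.

With $W$ a simple random walk, put
\[
\Ca(A)=\delta\sum_{v\in A}\sum_{w\sim v}\P_w(W\text{ never hits }A).
\]
A walk started at distance $s$ from $A$ hits it with probability at most $C\Ca(A)/s$. If $A\subset B(x,2\rho)$, a walk started in $B(x,5\rho)$ hits $A$ before leaving $B(x,10\rho)$ with probability at least $c\Ca(A)/\rho$ \cite[Chapter 6]{LL}.

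We call an event \emph{likely} if the stated choice of parameters makes its probability as close to one as we wish, for all large $n$.

\subsection{Known results on LERW}
We use three results.

\begin{theorem}[{\cite[Theorem 1 and Section 6.1]{Koz}}]\label{th:kozma}
Let $P$ be a bounded polyhedral domain and $a\in P$. The loop-erasure of a walk on $2^{-n}\Z^3$ from $a$, stopped at $\partial P$, converges in law in the Hausdorff metric. For every similarity $\phi$, the limit for $(\phi P,\phi a)$ is the image under $\phi$ of the limit for $(P,a)$.
\end{theorem}
Kozma treats rotations and dilations. Translations and reflections then follow from the symmetries of the lattice.

\begin{lemma}[{\cite[Lemmas 3.2 and 3.3]{SS}}]\label{lem:hit}
For every $p$ there are $\alpha,C>0$ with the following property. Let $\gamma$ be the loop-erasure of a walk from a vertex $x$, run forever or up to any random time. Let $v\in\R^3$ and $\delta\leq s<r$. Outside an event of probability $C(s/r)^p$, if $\gamma$ meets $B(v,s)$ and is not contained in $B(v,r)$, then a walk started anywhere in $B(v,s)$ hits $\gamma\setminus B(v,s)$ before leaving $B(v,r)$ with probability at least $1-C(s/r)^\alpha$.
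\end{lemma}
To get this form, put $r'=\sqrt{sr}$. Apply Lemma 3.3 of \cite{SS} around $v$ with radii $2s,r'$ if $|v-x|>r'$, and Lemma 3.2 around $x$ with radii $4r',r/2$ otherwise. Then move the starting point by Harnack's inequality.

Take $p=4$ and cover $B(R)$ by balls of radius $s$. We find that for $R,\eta,\eps>0$ and small $s$, the following is likely when $\gamma$ has diameter at least $3\eta$:
\begin{equation}\label{eq:beurling}
\begin{gathered}
\text{from every $z\in B(R)$ within $s$ of $\gamma$, a walk hits $\gamma\setminus B(z,s)$}\\
\text{before leaving $B(z,\eta)$ with probability at least $1-\eps$.}
\end{gathered}
\end{equation}

\begin{lemma}[{\cite[Section 6]{SS}}]\label{lem:quasi}
Given $x,R,\eta$, for small $\rho$ it is likely that any two vertices of $\gamma_x\cap B(R)$ at distance at most $\rho$ are joined by a piece of $\gamma_x$ of diameter at most $\eta$.
\end{lemma}
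In \cite{SS} the walk is stopped on leaving a large ball. The statement for rays follows by transience.

\subsection{A decoupling inequality}
\begin{lemma}\label{lem:dec}
Let $B$ be a box or a ball, and let $B'$ be its $g$-neighbourhood. Let $f,f'\geq0$ be functions of the edges of $T$ in $B$ and of finitely many edges outside $B'$, respectively. If $\delta/g$ is small, then $\E[ff']\leq C\,\E[f]\,\E[f']$, where $C$ depends only on the shape of $(B,B')$.
\end{lemma}
\begin{proof}
It suffices to treat the wired UST of a large box. Fix configurations $\omega,\omega'$ of positive probability on the two sets of edges. Let $H$ be the graph obtained by contracting their present edges and deleting their absent ones. Then $\P(\omega,\omega')$ is proportional to the number $\tau(H)$ of spanning trees of $H$.

Let $I$ and $O$ be the sets of vertices whose distance from $B$ lies in $(g/3,g/3+\delta]$ and $(2g/3,2g/3+\delta]$. Write the Schur complement on $I\cup O$ of the Laplacian of $H$ as $\left(\begin{smallmatrix}A&-\Gamma\\-\Gamma^{\mathsf T}&A'\end{smallmatrix}\right)$, and let $\vartheta$ be the principal minor of the Laplacian on the remaining vertices. The matrix $\Pi=A^{-1}\Gamma A'^{-1}\Gamma^{\mathsf T}$ is the transition kernel on $I$ of a walk run until it hits $O$ and then until it hits $I$. It is similar to a positive semidefinite matrix, so it has eigenvalues $1=\lambda_1\geq\lambda_2\geq\dots\geq0$. By the matrix-tree theorem,
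\[
\tau(H/I)=\vartheta\det A',\qquad\tau(H/O)=\vartheta\det A,\qquad\tau(H/I/O)=\vartheta\,\1^{\mathsf T}A\1 ,
\]
where $H/I/O$ has $I$ and $O$ contracted to two separate vertices. Also $\tau(H)$ is $\vartheta\det A'$ times the common cofactor of $A(1-\Pi)$. The coefficient of $t$ in $\det(A(1-\Pi)+tA)$ equals this cofactor times $\1^{\mathsf T}A\1$, and it also equals $\det A\prod_{j\geq2}(1-\lambda_j)$. Hence
\[
\tau(H)=\frac{\tau(H/I)\,\tau(H/O)}{\tau(H/I/O)}\prod_{j\geq2}(1-\lambda_j).
\]
Each contracted graph has a cut vertex between $\omega$ and $\omega'$, so the fraction has the form $\Phi(\omega)\Phi'(\omega')$.

The function $z\mapsto\P_z(W\text{ first hits }I\text{ at }y)$ is harmonic in the $g/5$-neighbourhood of $O$, where $H$ is the lattice. Harnack's inequality gives $\Pi(x,y)\leq C\,\Pi(x',y)$ for all $x,x',y\in I$. So $\operatorname{tr}\Pi\leq C$ and $\lambda_2\leq1-1/C$, and the product lies in $[e^{-C^2},1]$. Thus $\P(\omega,\omega')$ is within a constant factor of a product function, which gives $\P(\omega,\omega')\leq C'\,\P(\omega)\P(\omega')$.
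\end{proof}

A \emph{cell} is a dyadic cube $\mathsf c$. If its side is $s$, then $\mathsf c^+$ and $\mathsf c^{++}$ are the concentric cubes of sides $3s$ and $9s$. Consider finitely many cells of the same side $s\geq C_0\delta$, with $C_0$ a large constant, and functions $Y_{\mathsf c}\geq0$ of the edges in $\mathsf c^{++}$. Split the cells into $K=12^3$ classes of spacing $12s$. H\"older's inequality across classes and Lemma~\ref{lem:dec} within each class give
\begin{equation}\label{eq:mgf}
\log\E\exp\Big(\sum_{\mathsf c}Y_{\mathsf c}\Big)\leq C\sum_{\mathsf c}\E\big[e^{KY_{\mathsf c}}-1\big].
\end{equation}

\subsection{Regularity}
Part (a) of the next lemma is Schramm's finiteness lemma \cite{Sch}. Related three-dimensional statements appear in \cite{ACHS1,ACHS2}. The sets $X$ consist of dyadic points and do not depend on $n$.

\begin{lemma}\label{lem:reg}
Let $R,\eta>0$.
\begin{enumerate}[(a)]
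\item For a suitable finite set $X$, it is likely that the ray of every vertex of $B(R)$ meets $\cT(X)$ before moving distance $\eta$.
\item Given a finite set $X$, for small $\rho$ it is likely that any two vertices of $\cT(X)\cap B(R)$ at distance at most $\rho$ are joined by a path of $T$ of diameter at most $\eta$.
\item For a suitable finite set $X$ and small $\theta>0$, it is likely that every path of $T$ in $B(R)$ of diameter at least $\eta$ has capacity at least $\theta$, and is joined to $X$ by a path of $T$ of diameter at most $\eta$.
\item The largest number of disjoint paths of $T$ in $B(R)$ of diameter at least $\eta$ is tight.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $X_j=2^{-j}\Z^3\cap B(R_j)$ with $R_j=R+1+2\sum_{i\geq j}2^{-i/4}$. Apply Lemma~\ref{lem:hit} with $p=8$. Outside an event of probability $C2^{-j}$, for every $x\in X_j$ a walk from $B(x,2^{1-j})$ hits $\gamma_x$ before leaving $B(x,2^{-j/2})$ with probability at least $1/2$. By iteration, a walk from $y\in X_{j+1}$ then moves distance $2^{-j/4}$ without hitting $\cT(X_j)$ with probability at most $\exp(-c2^{j/4})$. By Wilson's algorithm, with probability at least $1-C2^{-j}$ all rays from $X_{j+1}$ meet $\cT(X_j)$ within distance $2^{-j/4}$. Sum over $j_0\leq j<n$ and take $X=X_{j_0}$ with $j_0$ large. Since $X_n$ contains every vertex of $B(R)$, (a) follows.

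(b) For two vertices on one ray, use Lemma~\ref{lem:quasi}. Otherwise they lie on $\gamma_x\setminus\gamma_y$ and $\gamma_y\setminus\gamma_x$ for some $x,y\in X$. Sample $\gamma_x$ first and then run the walk from $y$. Consider the first time this walk is in $B(R)$ and within $\rho$ of $\gamma_x$. By \eqref{eq:beurling}, it is likely to hit $\gamma_x$ before moving a further distance $\rho'$, where $\rho'\to0$ with $\rho$. Both vertices are then within $3\rho'$ of the point where the rays merge. Apply Lemma~\ref{lem:quasi} to each ray.

(c), (d) Take $X_0$ from (a) with $\eta/100$ in place of $\eta$. On each $\gamma_x$ with $x\in X_0$, place a mark whenever the ray has moved distance $\eta/100$ from the previous mark. The number of marks in $B(R)$ is tight, since each accounts for a separate displacement of this size by a transient walk. A path $P$ of diameter at least $\eta$ consists of two ray segments, so by (a) it contains a piece of some $\gamma_x$ of diameter at least $\eta/3$. It therefore contains a mark $v$, together with the parts of $\gamma_x$ that reach distance $\eta/100$ from $v$ in both directions. This proves (d).

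By (b), for small $r<\eta/2$ it is likely that $\gamma_x\cap B(v,r)\subset P$ for all such $P$. Now apply \eqref{eq:beurling} with $r/2$ in place of $\eta$. A walk from $v$ hits $P\setminus B(v,s)$ with probability at least $1/2$, so $\Ca(P)\geq cs$. Let $X$ be a grid of spacing much smaller than $s$, and let $y\in X$ be nearest to $v$. Sampling $\gamma_x$ and then $\gamma_y$, we see that $\gamma_y$ joins $\gamma_x$ without leaving $B(v,r)$, with conditional probability close to one. A union bound over the marks finishes the proof.
\end{proof}

For a cell $\mathsf c$ of side $s$, let $M(\mathsf c)$ be the largest number of disjoint paths of $T$ in $\mathsf c^+$ of diameter at least $s/2$. Among disjoint paths of diameter at least $s$, at most $M(\mathsf c)$ can meet $\mathsf c$.

\begin{lemma}\label{lem:count}
Let $s\geq C_0\delta$ be a power of two.
\begin{enumerate}[(a)]
\item For each $\lambda>0$ there is $C_\lambda$ such that, for finitely many cells of side $s$ and events $\xi_{\mathsf c}$ depending on the edges in $\mathsf c^{++}$,
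\[
\P\Big(\sum_{\mathsf c}\1_{\xi_{\mathsf c}}M(\mathsf c)\geq y\Big)\leq\exp\Big(-\lambda y+C_\lambda\sum_{\mathsf c}\P(\xi_{\mathsf c})^{1/2}\Big).
\]
\item There is $\theta_0>0$ such that, for $Cs\leq r\leq R$, the probability that some path of $T$ in a given ball of radius $R$ has diameter at least $r$ and capacity less than $\theta_0s$ is at most $C(R/s)^3e^{-r/(Cs)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:mgf}, Cauchy--Schwarz and scaling, it suffices to show that $\sup_n\E e^{\lambda M}<\infty$ for every $\lambda$, where $M$ belongs to the unit cell. A path of diameter $1/2$ meets at least $c2^j$ cells of side $2^{-j}$. Hence
\begin{equation}\label{eq:rec}
M\leq C2^{-j}\sum_{\mathsf c}M(\mathsf c),
\end{equation}
where the sum runs over at most $C8^j$ cells, and each term has the law of $M$ for $T_{n-j}$.

Fix $j$ with $2CK2^{-j}\leq1$. We show by induction on $n$ that $\E e^{M/m_0}\leq10$ if $m_0$ is large. For bounded $n$ this holds because $M$ is bounded. For larger $n$, the induction hypothesis, \eqref{eq:rec} and \eqref{eq:mgf} give $\E e^{2M/m_0}\leq C_1$, with $C_1$ independent of $m_0$ and $n$. So
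\[
\E e^{M/m_0}\leq e+\big(C_1\P(M>m_0)\big)^{1/2}\leq10
\]
by Lemma~\ref{lem:reg}(d). Using \eqref{eq:rec} and \eqref{eq:mgf} once more, with $j$ large depending on $\lambda$, bounds $\E e^{\lambda M}$.

(b) Call $\mathsf c$ weak if $\mathsf c^+$ contains a path of diameter at least $s/2$ and capacity less than $\theta_0s$. By Lemma~\ref{lem:reg}(c) this has arbitrarily small probability when $\theta_0$ is small and $C_0$ is large. Then \eqref{eq:mgf} shows that $l$ given cells are all weak with probability at most $(26e)^{-l}$. A path as in the statement meets only weak cells, so it yields a self-avoiding chain of $l\geq r/(Cs)$ touching weak cells. There are at most $C(R/s)^326^l$ chains of length $l$.
\end{proof}

\subsection{Invariance of finite subtrees}
The next result is close to those of \cite{ACHS1}, where Kozma's theorem is also applied after approximating a subtree by polyhedra. We give a proof because we need rotations.

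\begin{proposition}\label{prop:inv}
Let $X\subset\R^3$ be finite, $\phi$ a similarity and $\eps>0$. For all large $n,n'$ there is a coupling of $T=T_n$ and $T'=\phi^{-1}T_{n'}$ under which the following has probability at least $1-\eps$. For all $a,b\in X$, the path $T'[a,b]$ lies within $\eps$ of $T[a,b]$, and the tops of the two paths are within $\eps$ of each other.
\end{proposition}
\begin{proof}
\textbf{Step 1.} First run Wilson's algorithm from $X=\{x_1,\dots,x_l\}$ on both lattices, with the complement of a large cube as the root. Let $K_j,K_j'$ be the unions of the root and the first $j$ branches. We show by induction that they can be coupled so that they are likely to be close in the Hausdorff metric.

Take $\eta_1\gg\eta_2\gg\eta_3$ and suppose that $K_j,K_j'$ are within $\eta_3$. Let $\hat K$ be the union of the cubes of a fixed grid of side $\eta_3$ that lie within $\eta_3$ of $K_j$. It contains $K_j$ and $K_j'$, and it takes finitely many values. By \eqref{eq:beurling}, it is likely that the walk from $x_{j+1}$ hits $K_j$ within distance $\eta_1$ of the point where it first comes within $\eta_2$ of $K_j$. It is also likely to hit $K_j$ within distance $\eta_2/2$ of the point where it first hits $\hat K$. In that case the part of the walk after hitting $\hat K$ stays in the $\eta_2$-neighbourhood of $K_j$. So the loop-erasures of the walk stopped at $\hat K$ and at $K_j$ agree until they enter this neighbourhood, and they are within $2\eta_1$ of each other. The same holds for $K_j'$. If $x_{j+1}\in\hat K$, both branches are small. Otherwise Theorem~\ref{th:kozma} couples the two loop-erasures stopped at $\hat K$ so that they are close. This completes the induction.

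\textbf{Step 2.} Choose radii $r_0\ll r_1\ll\dots\ll r_{2l}$. It is likely that none of the $l$ walks returns to $B(r_i)$ after leaving $B(r_{i+1})$. Use the same walks for the algorithm rooted at infinity and for the algorithm rooted outside a cube containing $B(r_{2l})$. By induction on $j$, the first $j$ branches coincide in $B(r_{2l-2j})$. So $\cT(X)$ and $\cT'(X)$ can be coupled to be likely within any $\eps_1>0$ of each other in any given ball.

\textbf{Step 3.} By Lemma~\ref{lem:hit} and transience, choose $R_1\ll R_2$ so that two things are likely: all paths $T[a,b]$ lie in $B(R_1)$, and no ray from $X$ in either tree returns to $B(2R_1)$ after leaving $B(R_2/2)$. Let $z$ be the top of $T[a,b]$ and let $f$ be the first vertex of $\gamma_z$ outside $B(R_2)$. Choose $z^*,f^*\in\cT'(X)$ within $\eps_1$ of $z,f$.

Follow the three legs $T[a,z]$, $T[b,z]$, $T[z,f]$ in steps of size $\eps_1$ and apply Lemma~\ref{lem:reg}(b) to $T'$. This shows that $T'[a,z^*]$, $T'[b,z^*]$, $T'[z^*,f^*]$ lie within $\eps_2$ of the corresponding legs, where $\eps_2\to0$ with $\eps_1$. The first claim follows. The ray of $f^*$ avoids $T'[a,b]$, so the top of $T'[a,b]$ is the branch point of $a,b,f^*$ in $T'$. It lies on two of the three paths to $z^*$, and is therefore within $\eps_2$ of two different legs. The path in $T$ between points of different legs passes through $z$. So Lemma~\ref{lem:reg}(b) for $T$ shows that the top is close to $z$.
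\end{proof}

\section{The upper bound}\label{sec:upper}
From now on a \emph{box} $B$ has two square \emph{end faces} of side $w$ at distance $t$, and it may have any orientation. Let $N_n^\circ(B)$ be the number of components of $T_n\cap B$ that come within $\delta$ of both end faces and of no other face. Define
\begin{equation}\label{eq:kappa}
\kappa:=\inf_B\ \frac wt\ \liminf_{m\to\infty}\ \liminf_{n\to\infty}\ \frac{-\log\P(N_n^\circ(B)\geq m)}{m^{3/2}} .
\end{equation}

\begin{proposition}\label{prop:upper}
We have $0<\kappa<\infty$, and for every condenser $D$,
\[
\limsup_{k\to\infty}\limsup_{n\to\infty}k^{-3/2}\log\P(N_n^*(D)\geq k)\leq-\kappa\,\Cc(D)^{-1/2}.
\]
\end{proposition}
\begin{proof}
For large $m$, use cells of side $s$ between $Aw/\sqrt m$ and $2Aw/\sqrt m$. At most $Ctw^2/s^3$ of them meet $B$, and $N_n^\circ(B)\geq m$ implies $\sum M(\mathsf c)\geq cmt/s$. Lemma~\ref{lem:count}(a) with $\lambda=1$ bounds the probability by $\exp(-(c/A-C/A^3)(t/w)m^{3/2})$. Taking $A$ large shows that $\kappa>0$.

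Fix $0<\kappa'<\kappa$ and a small $\eps>0$. We choose $A$ large, and then $h<\eps$ small with $1/h$ an integer. Constants $c,C$ may depend on $D$.

\textbf{Step 1: boxes.} On the scale $Ah$, each layer $\{jh<u<(j+1)h\}$ of $D$ is almost flat. Fill it with boxes at positive distance from each other and from its boundary. Each box has $w=Ah$, axis parallel to $\nabla u$ and length $t=(1-\eps)h/|\nabla u|$, with $\nabla u$ taken at its centre. Shrink the end faces of a box by $h$ on all sides and extend the result along the axis across the layer. Call this a column. Let $\Xi$ be the set of points of $\overline D$ that lie in no column. For small $h$ the boxes can be placed so that the $h$-neighbourhood of $\Xi$ has volume at most $C/A$.

Let $Y=\sum M(\mathsf c)$, summed over the cells of side $s\asymp k^{-1/2}$ that meet this neighbourhood. A family of disjoint subtrees of $T$ that meet $\Xi$ and have diameter at least $ch$ has at most $CYs/h$ members. Apply Lemma~\ref{lem:count}(a), choosing first $\lambda$ and then $A$ large. Outside an event of probability $\exp(-\kappa'\Cc(D)^{-1/2}k^{3/2})$, every such family has at most $\eps k/h$ members.

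\textbf{Step 2: counting.} Suppose this bound holds and there are $k$ disjoint crossings of $D$. In each of them choose a crossing of each layer. Of these $k/h$ pieces, at most $\eps k/h$ meet $\Xi$. Every other piece stays in one column, so it joins the end faces of the corresponding box $B$ within some component of $T\cap B$.

Join a crossing of $D$ to such a component if they intersect. The crossings are disjoint subtrees of $T$, and so are the components, so this bipartite graph has no cycle. There are therefore at least $(1-\eps)k/h-k$ distinct components. Those that touch a side face meet $\Xi$, and number at most $\eps k/h$. So there are integers $m_B\in[0,k]$ with
\[
N_n^\circ(B)\geq m_B\quad\text{for all }B,\qquad\sum_Bm_B\geq(1-3\eps)k/h .
\]

\textbf{Step 3: optimization.} The boxes do not depend on $k$, so there are only polynomially many choices of $(m_B)$. By Lemma~\ref{lem:dec} and \eqref{eq:kappa}, each choice has probability at most $C'\exp(-\kappa'\sum_B(t/w)m_B^{3/2})$ for large $n$, with $C'$ independent of $k$. For small $h$,
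\[
\sum_B\frac{w^2}{t^2}=\sum_B\frac{\operatorname{vol}(B)\,|\nabla u|^3}{(1-\eps)^3h^3}\leq\frac{(1+C\eps)\Cc(D)}{h^3}.
\]
H\"older's inequality now gives
\[
\sum_B\frac tw\,m_B^{3/2}\geq\Big(\sum_Bm_B\Big)^{3/2}\Big(\sum_B\frac{w^2}{t^2}\Big)^{-1/2}\geq\frac{(1-C\eps)k^{3/2}}{\sqrt{\Cc(D)}} .
\]
Letting $\eps\to0$ and $\kappa'\uparrow\kappa$ proves the upper bound, whether or not $\kappa$ is finite.

Finally, let $D=(0,1)^3$. Take $k$ disjoint parallel tubes of width $ck^{-1/2}$ through $D$, running from $x_1=-1$ to $x_1=5$. In Wilson's algorithm, ask a walk started in each tube at $x_1=-1/2$ to stay in its tube until $x_1=4$, and never to return to $B(3)$ afterwards. This has probability at least $\exp(-Ck^{3/2})$ and gives $k$ disjoint crossings. Hence $\kappa<\infty$.
\end{proof}

\section{The lower bound}\label{sec:lower}
\subsection{Blocks}
For a finite vertex set $V$, let $G[V]$ be the restriction to $V$ of the inverse of the graph Laplacian. Let $G_Q[V]$ be the same with zero boundary conditions outside $Q$.

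\begin{definition}[Block]
A \emph{block} $\bB$ consists of an open box $Q$, numbers $\rho,\theta>0$, and \emph{anchors} $a_1,\dots,a_m$, $b_1,\dots,b_m\in Q$ at distance more than $10\rho$ from $\partial Q$. Let $e$ be the direction of the axis of $Q$. The \emph{ports} of $a_i$ and $b_i$ are the $10\rho$-neighbourhoods of the half-lines $a_i-[0,\infty)e$ and $b_i+[0,\infty)e$. All ports must be at positive distance from each other. We call the pair $(a_i,b_i)$ a \emph{strand}.

A tuple $S=(S_1,\dots,S_m)$ of disjoint self-avoiding lattice paths in $Q$ is \emph{admissible} if the following hold for each $i$. The path $S_i$ joins $a_i$ to $b_i$ and avoids the ports of the other strands. Its intersections with $B(a_i,2\rho)$ and $B(b_i,2\rho)$ both have capacity at least $\theta\rho$. The \emph{weight} of the block is
\[
Z_n(\bB)=(\rho/\delta)^m\sum_{S\text{ admissible}}\det G_Q[S],
\]
where $S$ also denotes the set of vertices of the paths.
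\end{definition}

Similarities act on blocks, scaling $\rho$ and preserving $\theta$. The weight makes no reference to an orientation of the strands, and this is what allows us to glue mirror images. The next two lemmas compare it with probabilities.

\begin{lemma}\label{lem:convert}
Let $S$ be admissible. The probability that $T$ contains $S$, and that the top of each $S_i$ lies in $B(a_i,2\rho)\cup B(b_i,2\rho)$, is at most $(C\rho/\delta)^m\det G[S]$.
\end{lemma}
\begin{proof}
Work in a large wired box with trees oriented towards the boundary, and then take the limit. Contract each $S_i$ to a vertex. Keep only those outgoing edges $(v,w)$ of this vertex whose tail $v$ lies in one of the two balls. Apply the directed matrix-tree theorem and take the Schur complement of the vertices outside $S$. The probability equals $\det G[S]\det\mathsf M$, where
\[
\mathsf M_{ij}=\sum_{(v,w)\text{ kept at }S_i}\big(\1_{\{i=j\}}-\P_w(W\text{ first hits }S\text{ in }S_j)\big).
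\]
This matrix has non-positive off-diagonal entries and non-negative row sums. Expanding its determinant by the matrix-tree theorem gives $\det\mathsf M\leq\prod_i\mathsf M_{ii}$. A walk contributing to $\mathsf M_{ii}$ must leave $B(a_i,10\rho)$ or $B(b_i,10\rho)$ before it hits $S_i$. So $\mathsf M_{ii}$ is at most twice the effective conductance between concentric spheres of radii $2\rho$ and $10\rho$, which is at most $C\rho/\delta$.
\end{proof}

Now take finitely many blocks with disjoint closures. For each strand $\sigma$, call one anchor its entrance and the other its exit. Arrange all the strands into $k$ \emph{sequences}, and write $\sigma'$ for the successor of $\sigma$. Assign to $\sigma$ a \emph{tube} $U_\sigma\subset\R^3$ that meets the blocks only in the ports of the exit of $\sigma$ and the entrance of $\sigma'$. The tubes must be disjoint, except that those of the last strands may meet each other. Suppose that for all admissible paths,
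\begin{equation}\label{eq:wire}
\sum_{v\in S_\sigma\cap U_\sigma}\sum_{w\sim v}\P_w\big(W\text{ stays in $U_\sigma$ and avoids $S_\sigma$ until it hits }S_{\sigma'}\big)\geq c_\sigma\frac{\rho_\sigma}{\delta},
\end{equation}
where $\rho_\sigma$ is the parameter of the block of $\sigma$. For a last strand, the walk must stay in $U_\sigma$ and avoid $S_\sigma$ forever.

\begin{lemma}\label{lem:glue}
In the wired UST of any sufficiently large box, the following has probability at least $\prod_{\bB}Z_n(\bB)\prod_\sigma c_\sigma$. There are admissible paths in all blocks such that the ray from the first entrance of each sequence stays in the paths and tubes of that sequence until it leaves the last path. After that it stays in the tubes of the last strands.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the large box and $\tau$ its number of spanning trees. Fix admissible paths with total vertex set $V$, and an edge $(v_\sigma,w_\sigma)$ as in \eqref{eq:wire} for each strand. The number of spanning forests rooted at $V$ and the boundary is $\tau\det G_\Lambda[V]$. As a quadratic form, $G_\Lambda$ dominates the direct sum of the $G_Q$ over the blocks, so $\det G_\Lambda[V]\geq\prod\det G_Q[S]$.

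Sample such a forest by Wilson's algorithm, starting from the $w_\sigma$. Suppose that each of these independent walks behaves as in \eqref{eq:wire}. Then adding the paths and the edges $(v_\sigma,w_\sigma)$ produces a spanning tree with the stated property. This tree determines the paths, since they join given anchors. It also determines the edges, since these leave the tops of the paths, and hence it determines the forest. Summing over edges and paths gives the bound.
\end{proof}

Suppose that the two blocks have the same $\rho$ and $\theta$, and that $U_\sigma$ is the $10\rho$-neighbourhood of a segment of length at most $\mu\rho$ from the exit of $\sigma$ to the entrance of $\sigma'$. Then we may take
\begin{equation}\label{eq:straight}
c_\sigma=\theta^2e^{-C(1+\mu)} .
\end{equation}
Indeed, by reversibility the left side of \eqref{eq:wire} can only decrease when $S_\sigma$ and $S_{\sigma'}$ are replaced by subsets. Keep their parts within $2\rho$ of the two anchors. Walks leave the first part and reach distance $4\rho$ from its anchor with total mass at least $\theta\rho/\delta$. They travel along the tube with probability at least $e^{-C(1+\mu)}$, and then hit the second part with probability at least $c\theta$. For tubes of any other fixed shape, the same argument gives a positive constant $c_\sigma$ independent of $n$.

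\subsection{A nearly optimal block}
A \emph{row} is a sequence of coaxial copies of a block in which consecutive copies are mirror images and are separated by a gap shorter than $\rho$. Corresponding anchors face each other, and we join them by straight tubes. Let $c(\bB)$ be the value in \eqref{eq:straight} when $\mu\rho$ is three times the largest distance from an anchor, along its port, to $\partial Q$.

\begin{proposition}\label{prop:block}
For every $\eps>0$ there is a block $\bB$, with $m$ strands, length $\ell$ and width $w$, such that for every similarity $\phi$ and all large $n$,
\[
Z_n(\phi\bB)\,c(\bB)^m\geq\exp\big(-(\kappa+\eps)(\ell/w)m^{3/2}\big).
\]
\end{proposition}
\begin{proof}
It suffices to prove this with $C\eps$ in place of $\eps$, for small $\eps$. By \eqref{eq:kappa} there is a box, written $B=[0,t]\times[0,w]^2$ in suitable Cartesian coordinates, with the following property. For infinitely many $m$ there are infinitely many $n$ with
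\[
\P(N_n^\circ(B)\geq m)\geq e^{-(\kappa+\eps)\cN},\qquad\cN:=(t/w)m^{3/2}.
\]
We take such an $m$ large, and then such an $n$ large. Use cells of side $s\in[w/\sqrt m,2w/\sqrt m)$. At most $C\cN$ of them meet $B$.

\textbf{Step 1: good cells.} Call a vertex \emph{deep} if it lies on a path of $T$ that reaches distance $s$ from it in both directions. Given $\rho_0\in(0,1)$, put $\rho_1=\rho_0/1000$. Given finite sets $X_{\mathsf c}$, call $\mathsf c$ \emph{good} if:
\begin{enumerate}[(G1)]
\item any two deep vertices of $\mathsf c^+$ at distance at most $\rho_0s$ are joined by a path of $T$ of diameter at most $s$;
\item every path of $T$ in $\mathsf c^+$ of diameter at least $\rho_1s$ is joined to $X_{\mathsf c}$ by a path of $T$ of diameter at most $\rho_1s$.
\end{enumerate}
This depends only on the edges in $\mathsf c^{++}$. A deep vertex lies on the ray of a vertex at distance about $s$ from it. So by scaling, Lemma~\ref{lem:reg}(a),(b) make (G1) likely, and Lemma~\ref{lem:reg}(c) makes (G2) likely, with $\rho_0$ and $|X_{\mathsf c}|$ independent of $m$. Apply Lemma~\ref{lem:count}(a), choosing first $\lambda$ large and then the probability of a bad cell small. Outside an event of probability $e^{-(\kappa+2)\cN}$,
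\begin{equation}\label{eq:bad}
\sum_{\mathsf c\text{ bad},\ \mathsf c\cap B\neq\varnothing}M(\mathsf c)\leq\frac{\eps^2tm}{10s}.
\end{equation}

\textbf{Step 2: isolated ends.} Suppose that $N_n^\circ(B)\geq m$ and \eqref{eq:bad} holds. Choose $m$ of the components counted by $N_n^\circ(B)$. The top of each is next to an end face. So the $i$th component contains a ray segment $P_i$ that starts next to the opposite end face and ends at the top.

Consider the planes $x_1=t'$ with $t'\in4s\Z$. Say that $P_i$ is spoiled at a plane if it meets a bad cell within $\delta$ of that plane. A cell is within $\delta$ of at most one plane. By \eqref{eq:bad}, there are planes at $t_0\in[\eps t,2\eps t]$ and $t_1\in[t-2\eps t,t-\eps t]$ at each of which at most $\eps m/2$ paths are spoiled. Keep $m'=\lceil(1-\eps)m\rceil$ paths that are spoiled at neither.

Traversing $P_i$ from left to right, let $v_i$ be its first vertex with $x_1\geq t_1$, and let $u_i$ be the last earlier vertex with $x_1\leq t_0$. Both lie in good cells. The paths $P_j$ are deep near the two planes, and a path of $T$ between two of them must leave $B$ through an end face. So by (G1), no $P_j$ with $j\neq i$ comes within $\rho_0s$ of $u_i$ or $v_i$. Apply (G2) to the pieces of $T[u_i,v_i]$ that start at $u_i$ and at $v_i$ and stop at distance $\rho_1s$. This gives points $a_i,b_i$ of the sets $X_{\mathsf c}$, joined to these pieces by paths of diameter at most $\rho_1s$. Put $\rho=3\rho_1s$. The paths $S_i=T[a_i,b_i]$ then satisfy:
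\begin{enumerate}[(E1)]
\item $S_i\subset B\cap\{t_0-\rho\leq x_1\leq t_1+\rho\}$, and $a_i$ and $b_i$ are within $\rho$ of the planes at $t_0$ and $t_1$ respectively;
\item $S_j$ is at distance at least $100\rho$ from $a_i$ and $b_i$ for $j\neq i$;
\item the top of $S_i$ is within $\rho$ of $a_i$ or $b_i$;
\item every path of $T$ joining $S_i$ to $S_j$, $j\neq i$, has diameter at least $\eps t/2$.
\end{enumerate}
For (E3), note that the top of $S_i$ is one of the two points at which it joins the ray segment $P_i$.

The planes and the points $a_i,b_i$ range over a set of size $e^{O(m\log m)}$ that does not depend on $n$. So for large $m$ there is one choice for which (E1)--(E4) hold with probability at least
\[
p:=e^{-(\kappa+2\eps)\cN}
\]
for infinitely many $n$. Fix this choice. Let $g=wm^{-1/4}$, and let $\bB$ be the block with these anchors, this $\rho$, $\theta=m^{-3}$ and
\[
Q=(t_0-g,t_1+g)\times(-g,w+g)^2 .
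\]
By (E1) and (E2), its ports are at positive distance from each other, and the $\rho$-neighbourhood of each $S_i$ avoids the ports of the other strands.

\textbf{Step 3: copies.} By (E4) and Lemma~\ref{lem:reg}(b), there is $\rho'>0$ such that, at a loss of $p/4$ in probability, the $S_i$ are also at mutual distance at least $\rho'$. Apply Proposition~\ref{prop:inv} with error smaller than $\min(\rho,\rho'/3,p/4)$. For every $\phi$ and \emph{all} large $n$, the following has probability at least $p/2$. The paths $T_n[\phi a_i,\phi b_i]$ are disjoint, lie in the image of the $\rho$-neighbourhood of the set in (E1), avoid the ports of the other strands of $\phi\bB$, and have their tops as in Lemma~\ref{lem:convert}.

Now use Lemma~\ref{lem:count}(b), with cells whose side is of order $m^{-3}$ times the width of $\phi\bB$. Since $\rho$ is of order $wm^{-1/2}$, the capacity condition fails with probability at most $e^{-m^2}\leq p/4$. So the paths are admissible with probability at least $p/4$.

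For these paths, $\log(\det G[S]/\det G_{\phi Q}[S])$ is the mass, under the random walk loop measure, of the loops that meet both $S$ and the complement of $\phi Q$ \cite[Chapter 9]{LL}. By the local central limit theorem, the loops of diameter at least $g/2$ that meet a fixed bounded set have mass $O(g^{-3})=O(m^{3/4})$, uniformly in the mesh. Summing Lemma~\ref{lem:convert} over $S$ gives
\[
Z_n(\phi\bB)\geq p\,e^{-O(m)} .
\]
Since $g/\rho=O(m^{1/4})$, we have $c(\bB)^{m'}\geq e^{-O(m^{5/4})}$. The block has $m'$ strands, length at least $(1-4\eps)t$ and width $w+2g$, so its value of $(\ell/w)m^{3/2}$ is at least $(1-6\eps)\cN$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
By Proposition~\ref{prop:upper}, only the lower bound for $N_n(D)$ remains. Fix $\eps>0$ and the block $\bB$ of Proposition~\ref{prop:block}, with $m$ strands. A row of copies of width $\varsigma$ contributes a factor at least
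\begin{equation}\label{eq:row}
\exp\big(-(\kappa+\eps)m^{3/2}\varsigma^{-1}\times\text{length}\big)
\end{equation}
to the product in Lemma~\ref{lem:glue}.

The field $J=|\nabla u|\nabla u/\Cc(D)$ is divergence free. By the coarea formula its flux is $1$, and
\[
\int_D|J|^{3/2}\,dx=\Cc(D)^{-1/2}.
\]
Extend its flow lines to the range $-\eps'\leq u\leq1+\eps'$, with $\eps'\leq\eps$ small, and call the enlarged domain $D'$. We choose an integer $q$, then a number $L$, and then let $k\to\infty$.

\textbf{Step 1: stream tubes.} Cover all but a fraction $\eps$ of the flux through $E$ by finitely many disjoint compact patches in the interior of $E$. Give each a smooth chart in which flux is area. In these charts choose $\lceil k/(qm)\rceil$ disjoint squares of area $(1-2\eps)qm/k$. The flow lines through a square form a \emph{stream tube}.

At $x\in D$, the cross-section of a stream tube is, up to relative error $o(1)$, a parallelogram of area $(1-2\eps)qm/(k|J(x)|)$. Its shape stays in a compact set. If $q$ is large, it therefore contains, with room to spare, $q$ disjoint squares of side $\varsigma(x)$, where
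\[
\varsigma(x)^2=\frac{(1-3\eps)m}{k|J(x)|}.
\]
In $D'\setminus D$ the same is true with some side of order $k^{-1/2}$.

\textbf{Step 2: rows.} Cut each stream tube into pieces of length comparable to $Lk^{-1/2}$. After rescaling by $\sqrt k$, these pieces are uniformly close to straight prisms. Place in each piece $q$ parallel rows of width $\varsigma$, leaving a free length of order $k^{-1/2}$ at both ends. Summing the exponents in \eqref{eq:row} along all stream tubes gives at most
\[
(\kappa+C\eps)\,k^{3/2}\sum_{\text{stream tubes}}\text{flux}\times\int|J|^{1/2}\,dl+C\eps k^{3/2}
\leq(\kappa+C'\eps)\,k^{3/2}\int_D|J|^{3/2}\,dx ,
\]
where $dl$ is arc length along the part of the stream tube in $D$, and $C,C'$ depend only on $D$ and $\kappa$.

\textbf{Step 3: junctions.} Between two consecutive pieces, $qm$ ports enter the free region from each side. Join them in pairs by disjoint tubes inside the stream tube. After rescaling, the possible arrangements of ports form a precompact family with mutual distances bounded below. So the tubes can be chosen with $c_\sigma\geq c(q,\bB,D)>0$, independently of $k$ and $L$. There are $O(k^{3/2}/L)$ such tubes. For large $L$ they contribute a factor at least $\exp(-\eps k^{3/2})$.

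Finally, lead the tube of each last strand out through the end of its stream tube, and add to it the complement of $D'$. Since $F$ faces the unbounded component of the complement of $\overline D$, a chain of balls gives $c_\sigma\geq k^{-C}$ for large $k$. These factors contribute $\exp(-O(k\log k))$.

\textbf{Step 4.} We have built at least $k$ sequences. Each starts beyond $E$ and ends beyond $F$. On the event of Lemma~\ref{lem:glue}, their rays are disjoint until they first reach $\{u\geq1\}$. The part of each ray just before this time crosses $D$ and ends at the top of its component in $T\cap D$. Distinct tops belong to distinct components, so $N_n(D)\geq k$. This event is local, so the bound passes from wired boxes to $T_n$. For each $k$ only finitely many copies of $\bB$ are used, so for all large $n$,
\[
\P(N_n(D)\geq k)\geq\exp\big(-(\kappa+C\eps)k^{3/2}\Cc(D)^{-1/2}\big).
\]
Letting $\eps\to0$ completes the proof. \qed

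\subsection{Proof of Theorem~\ref{th:arms}}
The UST of $\Z^3$, viewed at scale $2^j$, is $T_j$. Fix a small $\eta>0$. A path from $B(r)$ to the complement of $B(R)$ crosses every shell $\{(1+\eta)2^j<|x|<2^{j+1}\}$ with $r\leq2^j\leq R/2$. By Proposition~\ref{prop:upper}, for large $k$ and $j\geq j_0(k)$, such a shell has $k$ disjoint crossings with probability at most
\[
\exp\Big(-(\kappa_*-\eta)k^{3/2}\log\frac2{1+\eta}\Big).
\]
Lemma~\ref{lem:dec}, applied to balls, lets us multiply these bounds at the cost of a constant $C(\eta)$ per shell. This constant is negligible for large $k$. The upper bound follows by taking $\eta$ small.

For the lower bound, carry out Steps 1--3 of the previous proof in the shell $\{1<|x|<2\}$, without extending it. Here the stream tubes are cones. Repeat the construction in the dilates of the shell by $2^j$, joining consecutive shells as in Step 3. Start at a dyadic radius in $(r/4,r/2]$ and stop at one in $[2R,4R)$, where the last tubes are attached. Up to powers of two, only finitely many copies of $\bB$ occur. So Proposition~\ref{prop:block} applies to all of them once $r\geq r_0(k,\eps)$.

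Each shell contributes a factor at least $\exp(-(\kappa_*+\eps/2)k^{3/2}\log2)$ if the parameters are chosen small enough. By scaling, the last tubes contribute a factor that does not depend on $R$. On the event of Lemma~\ref{lem:glue}, the first entrances of the sequences lie in $B(r)$ and have disjoint rays up to the exit from $B(R)$. They therefore lie in distinct components of $T\cap B(R)$. Hence
\[
q_k(r,R)\geq c(k)\,(R/r)^{-(\kappa_*+\eps/2)k^{3/2}},
\]
which gives the lower bound for large $R$. \qed

\end{document}
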